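# Thresholds in the Brownian regularity of a single Airy$_\beta$ curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Airy$_\beta$ line ensemble is the edge scaling limit of Dyson Brownian motion at inverse temperature $\beta>0$. When $\beta=2$, its curves are known to resemble Brownian motion in a strong sense. We determine for which $\beta$ the same is true. On a compact interval, the increments of any one curve have a bounded density with respect to Wiener measure if and only if $\beta\ge 1+1/\sqrt2$. Below this value the density fails to lie in $L^p$ for large $p$. We find the critical exponent up to a constant factor, and it has an essential singularity at the threshold. We also prove that each curve is absolutely continuous with respect to Brownian motion for all $\beta\ge 4/5$, a range that includes values at which the Dyson particles collide. The density bounds come from a many-particle Hardy inequality with one frozen particle, which holds uniformly in the number of particles.

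## 1. Introduction

### 1.1. The Airy$_\beta$ line ensemble

The extreme particles of a one-dimensional gas with logarithmic repulsion have universal fluctuations, which depend only on the inverse temperature $\beta$. At a fixed time they are described by the spectrum of the stochastic Airy operator [RRV]. When the gas evolves, their trajectories converge to a stationary family of continuous curves
$$\mathcal A^\beta_1\ge\mathcal A^\beta_2\ge\cdots,$$
the *Airy$_\beta$ line ensemble* [Lan, GXZ, HZ]. The values $\beta=1,2,4$ correspond to real, complex and quaternionic matrix diffusions. At $\beta=2$ one obtains the Airy line ensemble, whose top curve is the Airy$_2$ process of the Kardar–Parisi–Zhang universality class.

Set $\theta=\beta/2$ and $\mathcal L_k=\theta^{1/2}\mathcal A^\beta_k$, so that each curve has diffusion rate one.

**How Brownian is one curve?** The question has several forms, of increasing strength. One may ask that $\mathcal L_k$ converge to Brownian motion under magnification about a point. One may ask that its increments on $[0,T]$ be absolutely continuous with respect to the standard Wiener measure $W=W_T$. Finally, one may ask that events which are rare for Brownian motion be comparably rare for $\mathcal L_k$. This last form is the one that transfers probability estimates.

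When the law of $\mathcal L_k(\cdot)-\mathcal L_k(0)$ on $[0,T]$ is absolutely continuous with respect to $W$, we write $Z_{k,T}$ for its density. For $\beta=2$ all three forms are known, through the Brownian Gibbs property [CH, Ham, CHH, Dau]. That property fails for every other $\beta$. Our first theorem decides the strongest form for all $\beta$. Let
$$\beta_*=1+\frac1{\sqrt2}=1.7071\ldots$$

**Theorem 1.1.** *Let $\beta>0$, $k\in\mathbb N$ and $T>0$.*

1. *If $\beta\ge\beta_*$, there is $\Lambda=\Lambda(\beta,k)<\infty$ such that, for every Borel set $A$,*
$$\mathbb P\big(\mathcal L_k(\cdot)-\mathcal L_k(0)\in A\big)\le e^{\Lambda T}\,W(A).$$
2. *If $\beta<\beta_*$, there is $p=p(\beta)<\infty$ such that $\mathcal L_k(\cdot)-\mathcal L_k(0)$ has no density in $L^p(W)$.*

Thus the curves have bounded densities in the quaternionic case, but not in the real case.

The next theorem describes how integrability is lost. For $|\beta-1|<1/\sqrt2$, set
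$$\nu=\tfrac12\sqrt{1-2(\beta-1)^2},$$
and set $\nu=0$ for $\beta\ge\beta_*$. Let $p_c=\sup\{p\ge1: Z_{k,T}\in L^p(W)\}$.

**Theorem 1.2.** *There is an absolute constant $c>0$ such that, for all $\beta\in[1,\beta_*)$, $k\in\mathbb N$ and $T>0$,*
$$c\,e^{2\pi/\nu}\le p_c\le 42\,e^{2\pi/\nu}.$$

For $\beta<1$, neighbouring Dyson particles collide [CL], so their joint law is not absolutely continuous with respect to independent Brownian motions. One might expect the same to hold for a single curve. For $\beta$ close to one, it does not.

**Theorem 1.3.** *The density $Z_{k,T}$ exists for all $\beta\ge4/5$, $k\in\mathbb N$ and $T>0$.*

We do not expect $4/5$ to be optimal, and we do not know whether absolute continuity fails for small $\beta$.

### 1.2. Two applications

The threshold $\beta_*$ can be seen in a simple event. Write $\operatorname{osc}f=\max_{[0,T]}f-\min_{[0,T]}f$.

**Corollary 1.4 (Narrow tubes).** *If $\beta\ge\beta_*$, then*
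$$\lim_{\delta\searrow0}\ \delta^2\log\mathbb P(\operatorname{osc}\mathcal L_k\le2\delta)=-\frac{\pi^2T}8,$$
*as for Brownian motion. If $\beta<\beta_*$, the limit inferior is strictly larger.*

This is proved in Section 5. The second application bounds the probability of a near maximum far from the maximiser.

**Corollary 1.5 (Near maxima).** *Let $\beta\ge\beta_*$, and let $t_*$ be the almost surely unique maximiser of $\mathcal L_k$ on $[0,T]$. For $\delta>0$ and $\varepsilon\in(0,1)$,*
$$\mathbb P\Big(\mathcal L_k(t)\ge \mathcal L_k(t_*)-\varepsilon\delta^{1/2}\text{ for some }t\in[0,T]\text{ with }|t-t_*|\ge\delta\Big)\le4e^{\Lambda T}\varepsilon .$$

*Proof.* For Brownian motion the probability is at most $4\varepsilon$, by [CHH, Proposition 2.2]. Apply Theorem 1.1(1). ∎

### 1.3. Related work

**The case $\beta=2$.** Corwin and Hammond [CH] proved the Brownian Gibbs property of the parabolic Airy line ensemble and deduced local absolute continuity. Hammond [Ham] gave a quantitative comparison with Brownian bridge. Calvert, Hammond and Hegde [CHH] showed that the density of each curve against Brownian motion lies in every $L^p$, and Dauvergne [Dau] showed that it is bounded.

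A remark in the arXiv version of [Dau] says that boundedness is lost when the parabola is removed. This conflicts with Theorem 1.1 at $\beta=2$, and we believe the remark to be an oversight. Removing the parabola multiplies the density at $f$ by a constant times $\exp\sum_i\int_0^T(f_i(T)-f_i(s))\,ds$. This is dominated by the decay $\exp\{-(\frac23+o(1))\sum_i(f_i(T)-\min f_i)^{3/2}\}$ supplied by [Dau, Theorem 1.1].

**General $\beta$.** Landon [Lan] constructed the ensemble for $\beta\ge1$ and proved that its local limits are Brownian. Gorin, Xu and Zhang [GXZ] constructed it for all $\beta>0$, and noted that it was unknown how to extend the Brownian Gibbs approach. Huang and Zhang [HZ] characterised it by a pole evolution. They also describe the top curves locally as a Dyson Brownian motion with drift, which is a natural route to qualitative absolute continuity when $\beta\ge1$. For $\beta\ge2$, Wu [Wu] used log-concavity to compare convex functionals of the curves with those of Brownian motion. We know of no earlier bound on the density for $\beta\ne2$, and of no absolute continuity result for $\beta<1$.

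**Tools from elsewhere.** The link between Dyson's dynamics and inverse-square Schrödinger operators goes back to Calogero [Cal] and Sutherland [Sut]. Proving Hardy inequalities by a choice of vector field is classical; see [HHLT, Lun] for many-particle versions. Computing moments through replicas is standard for directed polymers [Bol]. The scale ratio $e^{\pi/\nu}$ is familiar from the Efimov effect, and [MDP] studies that effect for three particles on a line with inverse-square forces and unequal masses. We also use the forward–backward decomposition of Lyons and Zheng [LZ] and a variational argument of Goldstone and Jaffe [GJ].

### 1.4. Method of proof

For $\beta\ge1$, Dyson Brownian motion is a system of ordered Brownian paths reweighted by the pair potential $-g/r^2$, where
$$g=\theta(1-\theta).$$
The potential is attractive when $\beta<2$. The density of the $k$th curve at a path $f$ is the partition function of the other curves, with $f$ acting as a wall.

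Two moving particles can withstand an attraction up to $g=1/4$, which is never exceeded. A particle next to a *motionless* wall has half as much kinetic energy, and can withstand only $g\le1/8$. The equation $g=1/8$ gives $\beta_*$. Below the threshold, a curve that stays nearly constant binds its neighbour, and narrow tubes become exponentially more likely than they are for Brownian motion.

The main work is the converse. We freeze the $k$th particle and bound the energy of the other $N-1$ from below, uniformly in $N$. At $\beta=\beta_*$ none of the kinetic energy of the nearest neighbours can be spared, and the distant particles may push those neighbours towards the wall with an arbitrarily large force. We construct a vector field, depending on the configuration, that cancels this force at the wall. For Theorem 1.2 we let $p$ replicas share one moving wall. Its kinetic energy protects all but a range of scales of ratio $\sqrt p$, while binding needs a ratio of order $e^{\pi/\nu}$.

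### 1.5. Organization

Section 2 sets up the prelimit and states the main bound for it. Section 3 reduces that bound to the frozen particle inequality, which is proved in Section 4. Section 5 treats narrow tubes and completes the proofs of Theorems 1.1 and 1.2. Section 6 proves Theorem 1.3.

## 2. Notation and setup

Constants $c,C$ may depend on $\beta$ and $k$, but not on $N$.

### 2.1. Dyson Brownian motion at the edge

Let $a=\frac12N^{-1/3}$ and $\mathbb W=\{x\in\mathbb R^N:x_1>\dots>x_N\}$. Let
$$\psi(x)\propto\prod_{i<j}(x_i-x_j)^\theta\,e^{-a|x|^2/2}$$
be normalised so that $\mu_N=\psi^2dx$ is a probability measure on $\mathbb W$. We write $X$ for the stationary solution, with marginal $\mu_N$, of
$$dX_i=dB_i+\Big(\theta\sum_{j\ne i}\frac1{X_i-X_j}-aX_i\Big)dt.\tag{2.1}$$
The drift is $\nabla\log\psi$. Set $E_N=2\theta^{1/2}N^{2/3}$. We use three known facts.

* **(F1)** For every $\beta>0$, equation (2.1) has a unique ordered strong solution, with locally integrable drift. It is reversible for $\mu_N$, and for $\beta\ge1$ it stays in $\mathbb W$ [CL, ASZ].
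* **(F2)** The curves $X_j-E_N$ converge in law to $\mathcal L_j$, locally uniformly and jointly in finitely many $j$ [GXZ, HZ]. The points $\mathcal L_j(0)$ are almost surely distinct [RRV].
* **(F3)** The function $\mathsf M(x)=\theta\sum_j(E_N+\mathrm i\theta^{1/2}-x_j)^{-1}-aE_N$ satisfies $\int|\mathsf M|^2d\mu_N\le C$ for large $N$.

Fact (F3) is [BMP, Theorem 1.1] at the point $z=2+\mathrm iN^{-2/3}$. Indeed, $\mathsf M=-\theta^{1/2}N^{1/3}(s_N(z)+1)$, where $s_N$ is the empirical Stieltjes transform of the points $2x_j/E_N$. That theorem gives $\mathbb E|s_N(z)-m_{\rm sc}(z)|^2\le CN^{-2/3}$, and $m_{\rm sc}(z)=-1+O(N^{-1/3})$. We need (F3) only in Section 6.

### 2.2. Two consequences of equilibrium

**Lemma 2.1.** *On $[0,T]$, each process $X_i-X_i(0)$ is the average of two, possibly dependent, standard Brownian motions. For every bounded Lipschitz $\varphi$,*
$$\mathbb E\big(\varphi(X(t))-\varphi(X(0))\big)^2\le t\int|\nabla\varphi|^2d\mu_N.$$

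*Proof.* For smooth $\varphi$, apply Itô's formula to $\varphi(X)$ and to its time reversal, and subtract. The drift terms cancel. So an increment of $\varphi(X)$ is half the difference of a forward and a backward martingale increment, each with bracket $\int|\nabla\varphi|^2(X)\,ds$. This gives the inequality, and the choice $\varphi=x_i$ gives the first claim. Lipschitz $\varphi$ is handled by mollification. ∎

**Lemma 2.2.** *Fix $j\ge1$ and $m\in\{2,3\}$. Let $v$ be the vector $(x_j,\dots,x_{j+m-1})$ minus its mean. Under $\mu_N$, it has a density $\prod_{i<i'}(v_i-v_{i'})^\beta\,G_N(v)$ on the ordered vectors of sum zero. For large $N$,*
$$c\le G_N(0)\le C,\qquad G_N\le G_N(0),\qquad G_N(v)\ge e^{-C|v|}G_N(0)\ \text{ for }|v|\le c.$$

*Proof.* Remove the factor $\prod(v_i-v_{i'})^\beta$ from $\psi^2$, and drop the ordering among these $m$ particles. What remains is log-concave on a convex set, and symmetric in these particles. By Prékopa's theorem, its marginal $G_N$ is log-concave and symmetric on the whole sum-zero hyperplane. In particular it is largest at $0$.

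By (F2), some compact set of strictly ordered vectors has probability at least $1/2$ for large $N$. Hence $G_N\ge c_1$ at some point of this set. The convex hull of the permutations of that point contains a ball $\{|v|\le c_2\}$, so $G_N\ge c_1$ on the ball.

For $|v|\le c_2/2$, log-concavity gives $G_N(v)\ge(c_1G_N(0))^{1/2}$. Since the total mass is one, $G_N(0)\le C$. Log-concavity along rays now gives the last bound. ∎

### 2.3. The main bound in the prelimit

Fix $\eta=1/100$. We call $\beta$ *admissible* if $\beta>1$ and $\nu\le\eta$. This includes every $\beta\ge\beta_*$. For admissible $\beta$,
$$\theta\ge0.85,\qquad g\le g_+:=\tfrac18+\tfrac12\nu^2\le0.1251.$$
Set $L=\infty$ if $\nu=0$, and otherwise
$$L=\frac2\nu\arctan\frac\eta\nu\ \ge\ \frac\pi\nu-\frac2\eta.\tag{2.2}$$

**Theorem 2.3.** *Let $\beta$ be admissible and $k\in\mathbb N$. There are $\Lambda$ and $N_0$, depending on $\beta$ and $k$, with the following property. For $N\ge N_0$ and $T>0$, the process $X_k-X_k(0)$ on $[0,T]$ has a density $Z^N$ with respect to $W$, and*
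$$\|Z^N\|_{L^p(W)}\le e^{\Lambda T}\qquad\text{for all integers }2\le p\le e^{2L}.$$

*Proof of Theorem 1.1(1), and of the lower bound in Theorem 1.2.* Let $p'$ be conjugate to $p$. For bounded continuous $\Phi$, Theorem 2.3 and (F2) give
$$\big|\mathbb E\,\Phi(\mathcal L_k-\mathcal L_k(0))\big|\le e^{\Lambda T}\|\Phi\|_{L^{p'}(W)}.$$
So $Z_{k,T}$ exists and $\|Z_{k,T}\|_p\le e^{\Lambda T}$.

If $\nu=0$, let $p\to\infty$. If $0<\nu\le\eta$, then $p_c\ge\lfloor e^{2L}\rfloor$, and we use (2.2). If $\nu>\eta$, the lower bound holds for small $c$ because $p_c\ge1$, by Theorem 1.3. ∎

## 3. Proof framework

### 3.1. Moments through replicas

A direct computation, in which the three-body terms cancel, gives
$$V_N:=\frac{\Delta\psi}{2\psi}=-g\sum_{i<j}\frac1{(x_i-x_j)^2}+\frac{a^2|x|^2}2-\frac{aN}2-\frac{a\theta N(N-1)}2.\tag{3.1}$$
Write $x=(\xi,y)$, where $\xi=x_k$ and $y\in\mathbb R^{N-1}$ lists the other coordinates. For $\mathbf c\in\mathbb R^p$ with $c_1=0$, define
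$$\Omega_{\mathbf c}=\big\{(\xi,y^1,\dots,y^p):\ x^\alpha:=(\xi+c_\alpha,y^\alpha)\in\mathbb W\text{ for every }\alpha\big\}.$$

**Lemma 3.1.** *For $\beta\ge1$, the density $Z^N$ exists. Suppose that, for every $\mathbf c$ and every $\Psi\in C_c^\infty(\Omega_{\mathbf c})$,*
$$\int\Big(\tfrac12|\nabla\Psi|^2+\sum_{\alpha=1}^pV_N(x^\alpha)\Psi^2\Big)\ge-p\Lambda\int\Psi^2.\tag{3.2}$$
*Then $\|Z^N\|_p\le e^{\Lambda T}$.*

*Proof.* Apply Girsanov's theorem and Itô's formula up to the exit times from compact subsets of $\mathbb W$. Since $X$ stays in $\mathbb W$, we obtain, for $\Phi\ge0$,
$$\mathbb E\,\Phi(X)=\int_{\mathbb W}\psi(x)\,\mathbb E\Big[\Phi(x+B)\,e^{-\int_0^TV_N(x+B)}\,\mathbf 1\{x+B\subset\mathbb W\}\,\psi(x+B(T))\Big]dx.$$
Conditioning on $B_k=f$, with $\Phi=1$, gives a formula for $Z^N(f)$.

Multiply $p$ copies of this formula and integrate over $f$. In the resulting integral, write the starting points of the $k$th coordinates as $\xi+c_\alpha$. This yields
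$$\int(Z^N)^p\,dW=\int\langle\Psi_{\mathbf c},P^{\mathbf c}_T\Psi_{\mathbf c}\rangle\,dc_2\cdots dc_p,\qquad\Psi_{\mathbf c}=\prod_\alpha\psi(x^\alpha).$$
Here $P^{\mathbf c}_T$ is the Feynman–Kac semigroup of Brownian motion killed outside $\Omega_{\mathbf c}$, with potential $\sum_\alpha V_N(x^\alpha)$.

On a relatively compact open subset of $\Omega_{\mathbf c}$ the potential is bounded, and (3.2) bounds the norm of the corresponding killed semigroup by $e^{p\Lambda T}$. Monotone convergence gives $\langle\Psi_{\mathbf c},P^{\mathbf c}_T\Psi_{\mathbf c}\rangle\le e^{p\Lambda T}\|\Psi_{\mathbf c}\|^2$. Finally, $\int\|\Psi_{\mathbf c}\|^2dc_2\cdots dc_p=1$. ∎

### 3.2. The frozen particle inequality

Let $n=N-k$. Denote the distances from the $k$th particle to the others by
$$r_j=\xi-x_{k+j}\quad(1\le j\le n),\qquad s_i=x_{k-i}-\xi\quad(1\le i<k).$$
When $k=1$ we set $s_1=\infty$, so that terms involving $s_1$ vanish.

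For $\rho>0$, define a penalty $D_\rho$. If $\nu=0$, set $D_\rho=0$. Otherwise set
$$D_\rho(r)=\eta^2r^{-2}\,\mathbf 1\{r\notin[\rho,e^L\rho]\}.$$

**Proposition 3.2.** *Let $\beta$ be admissible. There are $\Lambda$ and $N_0$, depending on $\beta$ and $k$, such that the following holds. For all $N\ge N_0$, $\xi\in\mathbb R$, $\rho>0$ and $\phi\in C_c^\infty(\{y:(\xi,y)\in\mathbb W\})$,*
$$\int\Big(\tfrac12|\nabla_y\phi|^2+V_N(\xi,y)\phi^2\Big)dy\ \ge\ -\int\big(\Lambda+D_\rho(r_1)+D_\rho(s_1)\big)\phi^2\,dy.$$

Admitting this for now, we prove the main bound.

*Proof of Theorem 2.3.* We verify (3.2). If $\nu=0$, discard $|\partial_\xi\Psi|^2$ and apply Proposition 3.2 to each replica.

Suppose that $\nu>0$. Let $d_\alpha=\min(r_1^\alpha,s_1^\alpha)$ and $d=\min_\alpha d_\alpha$. With all the $y^\alpha$ fixed, $\xi$ ranges over an interval, and $d$ is its distance to the boundary. The one-dimensional Hardy inequality gives
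$$\int\tfrac12|\partial_\xi\Psi|^2\ge\int\frac{\Psi^2}{8d^2}.\tag{3.3}$$

Apply Proposition 3.2 in the variable $y^\alpha$, with $\rho=\rho_\alpha:=\min_{\alpha'\ne\alpha}d_{\alpha'}$. This is allowed because $\rho_\alpha$ does not depend on $y^\alpha$.

At most one replica has $d_\alpha<\rho_\alpha$, and its penalty is at most $2\eta^2d^{-2}$. Any other replica is penalised only at distances greater than $e^L\rho_\alpha\ge e^Ld$. The total penalty is therefore at most
$$2\eta^2(1+pe^{-2L})\,d^{-2}\le4\eta^2d^{-2},$$
which is covered by (3.3). ∎

## 4. Proving the frozen particle inequality

Throughout this section $\xi$ is fixed. Let $G$ be a locally Lipschitz vector field in the variable $y$. Expanding $\int|\nabla\phi-G\phi|^2\ge0$ gives
$$\int\big(\tfrac12|\nabla\phi|^2+V_N\phi^2\big)\ge\int\mathcal E_G\,\phi^2,\qquad\mathcal E_G:=V_N-\tfrac12(\operatorname{div}G+|G|^2).$$
It is therefore enough to find $G$ such that, almost everywhere,
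$$\mathcal E_G\ge-\Lambda-D_\rho(r_1)-D_\rho(s_1).\tag{4.1}$$

For a function $h$ of one variable, write $\mathcal Rh=-\frac12(h'+h^2)$. We call $h:(0,\infty)\to\mathbb R$ a *profile* if it is locally Lipschitz, vanishes at infinity, and satisfies $0.24\le-r^2h'(r)\le1$ almost everywhere. Every profile satisfies
$$\frac{0.24}r\le h(r)\le\frac1r,\qquad\mathcal Rh(r)\le\frac1{2r^2},\qquad\theta\,\frac{h(r)-h(r')}{r'-r}\ge\frac{0.204}{rr'}.\tag{4.2}$$

### 4.1. The particles below the wall

In this subsection $y_j=x_{k+j}=\xi-r_j$ and $\partial_j=\partial/\partial y_j$. Let $V_n$ be the potential (3.1) for these $n$ particles alone, with the same value of $a$. Then
$$V_n=\tfrac12\sum_j(\partial_jb_j+b_j^2),\qquad b_j=\theta\sum_{i\ne j}\frac1{r_i-r_j}-ay_j.$$
Introduce
$$z=\xi+1,\qquad q_j=\frac1{1+r_j},\qquad w_j=q_j^2,\qquad Y_j=\frac{q_j}{r_j},$$
$$S=\theta\sum_jq_j-az,\qquad u(t)=\frac{a^2t^2}2-a\theta n.$$
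The quantity $S$ is the force at unit distance above the wall, and $Y_j$ is a localised version of $1/r_j$. We will use
$$1-w_j\le2r_jq_j,\qquad Y_j=w_j+\frac{w_j}{r_j}.\tag{4.3}$$

**Lemma 4.1.** *Let $h$ be a profile and $\gamma\in[\frac12,k]$. Set $c_0=(k+1)(\theta+5)$ and $\tau=S-c_0$. Define*
$$G_j=b_j-f_j,\qquad f_j=\gamma\theta q_j+w_j\big(h(r_j)+\tau\big).$$
*Then, with $C$ depending only on $\beta$ and $k$,*
$$\begin{aligned}V_n-\tfrac12\sum_j(\partial_jG_j+G_j^2)\ \ge\ &\sum_j\mathcal Rh(r_j)+0.2\sum_{i<j}Y_iY_j+k\sum_jY_j\\&+\gamma\Big(\frac{S^2}2-u(z)\Big)-\frac{S^2}8-C(1+a^4z^2).\end{aligned}$$

*Proof.* Write $h_j=h(r_j)$. The left side equals $\sum_j(b_jf_j+\frac12\partial_jf_j-\frac12f_j^2)$. Since $\partial_jq_j=w_j$ and $\partial_jS=\theta w_j$,
$$\partial_jf_j=\gamma\theta w_j+2w_jq_j(h_j+\tau)-w_jh'(r_j)+\theta w_j^2.$$

*Step 1: two identities.* Symmetrising in $i,j$ and using $y_j=z-1/q_j$, we find
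$$\sum_jb_jq_j=\theta\sum_{i<j}q_iq_j-az\sum_jq_j+an=\frac1\theta\Big(\frac{S^2}2-u(z)\Big)-\frac\theta2\sum_jw_j.\tag{4.4}$$
Next, for any numbers $H_i,H_j$,
$$\frac{w_jH_j-w_iH_i}{r_i-r_j}=w_jH_jq_i+w_iH_iq_j+q_iq_j\frac{H_j-H_i}{r_i-r_j}.$$
Take $H_j=h_j+\tau$, and note that $\theta\sum_{i\ne j}q_i-ay_j=S-\theta q_j+a/q_j$. This gives
$$\begin{aligned}\sum_jb_jw_j(h_j+\tau)=&\sum_jw_j(h_j+\tau)(S-\theta q_j)+a\sum_jq_j(h_j+\tau)\\&+\theta\sum_{i<j}q_iq_j\frac{h_j-h_i}{r_i-r_j}.\end{aligned}\tag{4.5}$$

By (4.2), the last term in (4.5) is at least $0.204\sum_{i<j}Y_iY_j$. For the middle term, use $h_j\ge0$ and $\theta\sum_jq_j=\tau+c_0+az$. That term is at least
$$\frac a\theta\,\tau(\tau+c_0+az)\ge-\frac{|\tau|}\theta\,(ac_0+a^2|z|)\ge-\frac{S^2}8-C(1+a^4z^2).$$

*Step 2: the remaining terms.* Set aside the two terms just estimated, and the term $\gamma(S^2/2-u(z))$ coming from (4.4). What is left is a sum over $j$. Suppressing the index and substituting $S=\tau+c_0$, we see that its summand is
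$$\begin{aligned}&-\tfrac12wh'-\tfrac12w^2h^2\\&+wh\big[c_0+(1-\theta-\gamma\theta)q\big]\\&+w(1-\tfrac w2)\tau^2+w\tau\big[(1-w)h+c_0+(1-\theta-\gamma\theta)q\big]+O(w).\end{aligned}$$
In the third line, the singular terms $w\tau h$ and $-w^2\tau h$ have combined into $w\tau(1-w)h$. This is the cancellation for which $\tau$ was included in $f_j$.

We bound the three lines using (4.2) and (4.3).

* The first is at least $w\,\mathcal Rh\ge\mathcal Rh-(1-w)/(2r^2)\ge\mathcal Rh-Y$.
* In the second, the bracket is at least $5(k+1)$. So the line is at least $(k+1)w/r=(k+1)(Y-w)$.
* In the third, $0\le(1-w)h\le2$, so the bracket is bounded. Completing the square in $\tau$ shows that the line is at least $-Cw$.

The summand is thus at least $\mathcal Rh+kY-Cw$.

*Step 3: absorbing the error.* Let $\mathcal N=\sum_jw_j$. Since $Y_j\ge w_j$ and $w_j\le1$, we have $\sum_{i<j}Y_iY_j\ge(\mathcal N^2-\mathcal N)/2$. Hence $0.004\sum_{i<j}Y_iY_j-C\mathcal N$ is bounded below by a constant. This proves the lemma. ∎

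### 4.2. Both sides of the wall

*Proof of Proposition 3.2.* We construct a field that satisfies (4.1).

*Step 1: the profiles.* If $\nu=0$, let $\sigma\equiv0$. Otherwise let
$$\sigma(t)=-\nu\tan\big(\nu(t-L/2)\big)\quad\text{on }[0,L],$$
extended continuously by constants. Then $|\sigma|\le\eta$ and $-2\eta^2\le\sigma'\le0$. On $(0,L)$ we have $\sigma'+\sigma^2=-\nu^2$. Set
$$h_0(r)=\frac{\frac12+\sigma(\log(r/\rho))}r.$$
Then $-r^2h_0'=\frac12+\sigma-\sigma'\in[0.49,0.52]$, and
$$\mathcal Rh_0(r)=\frac{\frac14-\sigma'-\sigma^2}{2r^2}\ge\frac{g_+}{r^2}-D_\rho(r).$$

Below and above the wall we use, respectively,
$$h(r)=h_0(r)-\frac1{4(r+s_1)},\qquad\tilde h(s)=h_0(s)-\frac1{4(s+r_1)}.$$
Both are profiles. Using $h_0(r)\ge0.49/r$, we find
$$\mathcal Rh(r)-\frac{g_+}{r^2}\ge-D_\rho(r)+\frac{0.49}{4r(r+s_1)}-\frac5{32(r+s_1)^2},\tag{4.6}$$
and symmetrically for $\tilde h$.

*Step 2: the field.* On the lower particles, use the field of Lemma 4.1, with a value of $\gamma$ to be chosen as a function of $\xi$. On the particle $x_{k-i}$, use
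$$\theta\sum_{i'\ne i}\frac1{s_i-s_{i'}}+\tilde h(s_i).$$
The dependence of $h$ on $s_1$, and of $\tilde h$ on $r_1$, does not enter the divergence.

By (3.1),
$$\begin{aligned}V_N\ge V_n&-g\sum_{i<i'}\frac1{(s_i-s_{i'})^2}-\sum_j\frac{g_+}{r_j^2}-\sum_i\frac{g_+}{s_i^2}\\&-\sum_{i,j}\frac{g_+}{(s_i+r_j)^2}+\sum_{i\le k}u(x_i)-C.\end{aligned}$$
The upper components of $G$, together with the first sum, contribute exactly
$$\sum_i\mathcal R\tilde h(s_i)+\theta\sum_{i<i'}\frac{\tilde h(s_i)-\tilde h(s_{i'})}{s_{i'}-s_i}$$
to $\mathcal E_G$. Lemma 4.1 and (4.2) now give $\mathcal E_G\ge\mathrm I+\mathrm{II}$, where
$$\begin{aligned}\mathrm I=&\sum_j\Big(\mathcal Rh(r_j)-\frac{g_+}{r_j^2}\Big)+\sum_i\Big(\mathcal R\tilde h(s_i)-\frac{g_+}{s_i^2}\Big)-\sum_{i,j}\frac{g_+}{(s_i+r_j)^2}\\&+0.2\sum_{j<j'}Y_jY_{j'}+0.2\sum_{i<i'}\frac1{s_is_{i'}}+k\sum_jY_j,\\ \mathrm{II}=&\sum_{i\le k}u(x_i)+\gamma\Big(\frac{S^2}2-u(z)\Big)-\frac{S^2}8-C(1+a^4z^2).\end{aligned}$$

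*Step 3: the interaction terms.* We claim that $\mathrm I\ge-D_\rho(r_1)-D_\rho(s_1)$. Split the first line of $\mathrm I$ into three groups.

* *The two nearest particles, with their interaction.* By (4.6), and apart from the two penalties, these contribute at least
$$\frac{0.49}{4r_1s_1}-\frac{5/16+g_+}{(r_1+s_1)^2}\ge0.$$
* *Any other particle, with its interaction with the nearest particle on the opposite side.* By (4.6), a lower particle with $j\ge2$ contributes at least $-0.16\,r_j^{-2}$. By (4.3), this is at least $-0.16(Y_j^2+2Y_j)$. An upper particle with $i\ge2$ contributes at least $-0.16\,s_i^{-2}$.
* *The interactions with $i,j\ge2$.* Here $(s_i+r_j)^{-2}\le Y_j/(4s_i)+Y_j$. So these contribute at least
$$-0.016\Big(\sum_{j\ge2}Y_j\Big)^2-0.016\Big(\sum_{i\ge2}s_i^{-1}\Big)^2-0.13\,k\sum_jY_j.$$

For $t_1\ge t_2\ge\dots\ge0$, the sum $\sum_{j<j'}t_jt_{j'}$ is at least $\sum_{j\ge2}t_j^2$, and also at least $\frac12(\sum_{j\ge2}t_j)^2$. Since $0.16+2\cdot0.016<0.2$, the pair sums in $\mathrm I$ absorb all the quadratic losses. The term $k\sum_jY_j$ absorbs the linear ones. This proves the claim.

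*Step 4: the confinement terms.* It remains to choose $\gamma$ so that $\mathrm{II}\ge-\Lambda$. Since $a^3N=1/8$,
$$a^4z^2\le2a^2u(z)+\theta/4.$$

Suppose that $z\ge0$. For $i\le k$ we have $x_i\ge z-1$, so $u(x_i)\ge u(z)-a^2z$. As $\gamma\ge\frac12$, the terms in $S^2$ may be dropped, and
$$\mathrm{II}\ge(k-\gamma-Ca^2)\,u(z)-C.$$
If $u(z)\le0$, take $\gamma=k$. If $u(z)>0$, take $\gamma=\frac12$. In both cases $\mathrm{II}\ge-C$ for large $N$.

Suppose that $z<0$, and take $\gamma=k$. Now $S\ge a|z|$ and $\sum_{i\le k}u(x_i)\ge a^2z^2/2-ka\theta n$. So
$$\mathrm{II}\ge\tfrac38a^2z^2-C(1+a^4z^2)\ge-C$$
for large $N$. This proves (4.1). ∎

## 5. Below the threshold: narrow tubes

In this section $\beta>0$ is arbitrary.

### 5.1. A two-particle variational problem

On the half-strip $\{(v,y):|v|\le1,\ y\le v\}$, write $r=v-y$. Define
$$\lambda_\beta=\inf_F\frac{\frac12\int|\nabla F|^2r^\beta}{\int F^2r^\beta},$$
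over nonzero, compactly supported Lipschitz functions $F$ that vanish at $v=\pm1$.

Let $\Phi_\delta(f)=(2\delta-\operatorname{osc}f)_+$. This is the Lebesgue measure of the set of $\xi$ such that $|f-\xi|\le\delta$ throughout $[0,T]$. The principal Dirichlet eigenvalue of $[-\delta,\delta]$ gives
$$\int\Phi_\delta\,dW\le2\delta\,e^{-\pi^2T/(8\delta^2)}.\tag{5.1}$$

**Proposition 5.1.** $\displaystyle\liminf_{\delta\searrow0}\delta^2\log\mathbb E\,\Phi_\delta(\mathcal L_k)\ge-\lambda_\beta T$.

*Proof.* Take $F$ as above, with $|F|\le1$ and quotient $\lambda$, and extend it by zero to $|v|>1$. Set
$$\varphi_\xi(x)=F\Big(\frac{x_k-\xi}\delta,\frac{x_{k+1}-\xi}\delta\Big),\qquad m_\xi=\int\varphi_\xi^2\,d\mu_N,\qquad e_\xi=\frac12\int|\nabla\varphi_\xi|^2d\mu_N.$$
Let $O=\{|x_k-\xi|\le\delta\}$, and let $P_t$ be the semigroup of $X$. The operator $A=\mathbf 1_OP_{T/\ell}\mathbf 1_O$ is positive semidefinite on $L^2(\mu_N)$. By Lemma 2.1, $\langle\varphi_\xi,A\varphi_\xi\rangle\ge m_\xi-Te_\xi/\ell$. Jensen's inequality for the spectral measure gives, for large $\ell$,
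$$\mathbb P\big(X(jT/\ell)\in O\text{ for }0\le j\le\ell\big)\ge\langle\varphi_\xi,A^\ell\varphi_\xi\rangle\ge m_\xi\Big(1-\frac{Te_\xi}{\ell m_\xi}\Big)^\ell.$$

Let $\ell\to\infty$ along powers of two, integrate over $\xi$, and apply Jensen's inequality again. With $\bar m=\int m_\xi\,d\xi$ and $\bar e=\int e_\xi\,d\xi$, this yields
$$\mathbb E\,\Phi_\delta(X_k)\ge\bar m\,\exp(-T\bar e/\bar m).$$
After integration over $\xi$, only the law of the gap $x_k-x_{k+1}$ matters. Lemma 2.2 with $m=2$ shows that, for small $\delta$ and large $N$,
$$\bar m\ge c_F\,\delta^{2+\beta},\qquad\bar e/\bar m\le e^{C_F\delta}\lambda\,\delta^{-2}.$$
Let $N\to\infty$, then $\delta\searrow0$, and optimise over $F$. ∎

### 5.2. When the wall binds its neighbour

**Lemma 5.2.**

1. *For every $\beta$, $\lambda_\beta\le\pi^2/8$.*
2. *If $|\beta-1|<1/\sqrt2$, then $\lambda_\beta\le\dfrac{\pi^2}8-\dfrac2{9e^2}\,e^{-2\pi/\nu}$.*
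3. *If $\beta<1$, then $\lambda_\beta<\pi^2/8$.*

*Proof.* Let $\chi(v)=\cos(\pi v/2)$. Take $F=r^{-\theta}\phi$, where $\phi=\chi(v)\zeta(t)$, $t=1-y$, and $\zeta$ has compact support in $[3,\infty)$. Note that $t-2\le r\le t$. Integration by parts gives
$$\tfrac12\int|\nabla F|^2r^\beta=\int\big(\tfrac12|\nabla\phi|^2-g\,r^{-2}\phi^2\big).$$
Dilating $\zeta$ proves (1).

In case (2), $g=\frac18+\frac12\nu^2>0$, so
$$\lambda_\beta\le\frac{\pi^2}8+\frac{\int(\frac12\zeta'^2-g\,t^{-2}\zeta^2)}{\int\zeta^2}.$$
Define $\omega$ by $\pi/\omega=\pi/\nu+1$, so that $\nu^2-\omega^2\ge2\omega^3/\pi$. Let $R=3e^{\pi/\omega}$, and take $\zeta(t)=t^{1/2}\sin(\omega\log(t/3))$ on $[3,R]$. The numerator equals $(\omega^2-\nu^2)\pi/(4\omega)$, which is at most $-\omega^2/2$. The denominator is at most
$$R^2\int_0^\infty e^{-2s}\omega^2s^2\,ds=R^2\omega^2/4.$$
The ratio is thus at most $-2/R^2$, which proves (2).

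For (3) we follow [GJ]. Let $\mathcal Q(F)=\int(|\nabla F|^2-\frac{\pi^2}4F^2)r^\beta$. Take $F_R=\chi(v)\zeta(-y/R)$, where now $\zeta$ is smooth, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. Set
$$J(v)=\int_0^\infty\zeta\big((r-v)/R\big)^2r^\beta\,dr.$$
Since $\chi'^2-\frac{\pi^2}4\chi^2=\frac12(\chi^2)''$, two integrations by parts give
$$\mathcal Q(F_R)=R^{-2}\int\chi^2\,\zeta'(-y/R)^2\,r^\beta+\frac12\int_{-1}^1\chi^2J''\,dv=O(R^{\beta-1}).$$

Let $\Theta$ be smooth and compactly supported in the open half-strip. For large $R$, the associated bilinear form satisfies $\mathcal Q(F_R,\Theta)=-\beta\int\Theta\chi'r^{\beta-1}$. Choose $\Theta$ so that this is negative. Then $\mathcal Q(F_R+\varepsilon\Theta)<0$ when first $\varepsilon$ is small and then $R$ is large. ∎

### 5.3. Conclusions

*Proof of Theorem 1.1(2), and of the upper bound in Theorem 1.2.* Suppose that $Z_{k,T}$ exists and lies in $L^p$. For $\delta\le\frac12$ we have $\Phi_\delta\le1$, so Hölder's inequality gives
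$$\mathbb E\,\Phi_\delta(\mathcal L_k)\le\|Z_{k,T}\|_p\Big(\int\Phi_\delta\,dW\Big)^{1-1/p}.$$
By (5.1) and Proposition 5.1,
$$\frac{\pi^2}8-\lambda_\beta\le\frac{\pi^2}{8p}.$$
Parts (2) and (3) of Lemma 5.2 together cover $(0,\beta_*)$. So the left side is positive there, and $p$ is bounded in terms of $\beta$. In case (2) we obtain $p\le\frac9{16}\pi^2e^2\,e^{2\pi/\nu}\le42\,e^{2\pi/\nu}$. ∎

*Proof of Corollary 1.4.* The lower bounds follow from Proposition 5.1 and Lemma 5.2, because $\Phi_\delta\le2\delta\,\mathbf 1\{\operatorname{osc}\le2\delta\}$. For the upper bound, use $\mathbf 1\{\operatorname{osc}\le2\delta\}\le\Phi_{(1+\varepsilon)\delta}/(2\varepsilon\delta)$ with Theorem 1.1(1) and (5.1), and let $\varepsilon\searrow0$. ∎

## 6. Absolute continuity in the presence of collisions

Assume that $\beta\ge4/5$, and set $\kappa=\max(\theta,\frac12)$.

### 6.1. Two particles

**Lemma 6.1.** *Let $U\ge V$ solve*
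$$dU=dB_1+\frac\theta R\,dt,\qquad dV=dB_2-\frac\theta R\,dt,\qquad R=U-V,$$
*on a bounded time interval, with $U(0)=0$ and $R(0)=r_0\in(0,K)$. For every Borel $\Phi\ge0$,*
$$\mathbb E\big[\Phi(U);\ \max R<K\big]\le(K/r_0)^{\kappa/2}\,\|\Phi\|_{L^2(W)}.$$
*By reflection, the same holds for $V-V(0)$.*

*Proof.* We first regularise. Replace $\theta/r$ by $b(r)=\vartheta(r)/r$, where $\vartheta$ is smooth with values in $[\theta,\kappa]$, equals $\kappa$ on $(0,\varepsilon]$, and equals $\theta$ on $[2\varepsilon,\infty)$. The new gap $R_\varepsilon$ does not hit zero.

Its square has drift $2+4\vartheta(R_\varepsilon)$. The one-dimensional comparison theorem shows that $R_\varepsilon^2-R^2$ is a nonnegative submartingale. Its mean is at most $2\,\mathbb E\int\mathbf 1\{R\le2\varepsilon\}\,dt$, which tends to zero with $\varepsilon$. Hence the regularised pair converges to $(U,V)$ uniformly in probability.

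The event $\{\max R<K\}$ is open, and it suffices to treat bounded continuous $\Phi$. So it is enough to prove the bound for the regularised pair.

With respect to independent Brownian motions $U,V$, that pair has density
$$M=\exp\Big(\int b(R)\,dR-\int b(R)^2dt\Big)$$
on the event that $R$ stays positive. Let $V'$ be an independent copy of $V$, and define $R'=U-V'$ and $M'$ accordingly. The density of $U$, restricted to $\{\max R<K\}$, has second moment
$$\mathbb E\big[MM';\ R\text{ and }R'\text{ stay in }(0,K)\big].\tag{6.1}$$

Let $Q=r^2+r'^2$ and $\Theta=Q^{-\kappa/2}$. In what follows, a prime on $b$ or $\vartheta$ denotes evaluation at $r'$. By Itô's formula, the drift of $MM'\Theta(R,R')$ is $MM'$ times
$$\mathcal D=(\partial_r^2+\partial_{r'}^2+\partial_r\partial_{r'})\Theta+(2b+b')\partial_r\Theta+(2b'+b)\partial_{r'}\Theta+bb'\Theta.$$
A computation gives
$$\begin{aligned}-\frac{Q\mathcal D}\Theta&=\vartheta'(\kappa-\vartheta)\frac r{r'}+\vartheta(\kappa-\vartheta')\frac{r'}r+2\kappa(\vartheta+\vartheta')-\kappa^2-\kappa(\kappa+2)\frac{rr'}Q\\&\ge2\sqrt{\vartheta(\kappa-\vartheta)}\sqrt{\vartheta'(\kappa-\vartheta')}+2\kappa(\vartheta+\vartheta')-\tfrac32\kappa^2-\kappa.\end{aligned}$$

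If $\theta\ge\frac12$, then $\vartheta=\vartheta'=\kappa$, and the last line equals $\kappa(\frac52\kappa-1)>0$.

Otherwise $\kappa=\frac12$, and the last line is concave in each of $\vartheta,\vartheta'\in[\frac25,\frac12]$. At the corners it takes the values $0.005$, $0.025$ and $0.125$. So it is again positive.

Thus $MM'\Theta(R,R')$ is a nonnegative local supermartingale until $(R,R')$ leaves $(0,K)^2$. It follows that (6.1) is at most $\Theta(r_0,r_0)/\Theta(K,K)=(K/r_0)^\kappa$. The Cauchy–Schwarz inequality completes the proof. ∎

### 6.2. Three particles do not meet

**Lemma 6.2.** *For each $j$,*
$$\lim_{\delta\searrow0}\limsup_{N\to\infty}\ \mathbb P\Big(\min_{[0,T]}(X_j-X_{j+2})<4\delta\Big)=0.$$

*Proof.* Use a time grid of mesh $\delta^{2+\beta}$. By Lemma 2.2 with $m=3$, the probability that $X_j-X_{j+2}\le6\delta$ at a given grid time is at most $C\delta^{2+3\beta}$. By Lemma 2.1, the probability that $X_j$ or $X_{j+2}$ moves by $\delta$ within a given cell is at most $C\exp(-c\delta^{-\beta})$. Sum over the grid. ∎

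### 6.3. From two particles to the ensemble

*Proof of Theorem 1.3.* Fix $\varepsilon>0$. Divide $[0,T]$ into $m$ equal intervals. Let $\mathsf G$ be the event that:

* $X_j-X_{j+2}\ge4\delta$ on $[0,T]$, for $j\le k$;
* $|X_j-E_N|\le K$ on $[0,T]$ for $j\le k+1$, and $\int_0^T|\mathsf M(X(t))|^2dt\le K$;
* each $X_j$ with $j\le k+2$ oscillates by at most $\delta/2$ on each of the $m$ intervals;
* $X_j-X_{j+1}\ge\delta'$ at the endpoints of these intervals, for $j\le k$.

By Lemma 6.2, (F2) and (F3), we may choose $\delta,K,m,\delta'$, in this order, so that $\mathbb P(\mathsf G)\ge1-\varepsilon$ for large $N$. Constants below may depend on these choices.

At the start of each interval, select a cluster $I$. If $X_k-X_{k+1}<2\delta$, let $I=\{k,k+1\}$. Otherwise, if $k\ge2$ and $X_{k-1}-X_k<2\delta$, let $I=\{k-1,k\}$. Otherwise let $I=\{k\}$. On $\mathsf G$, throughout the interval, the cluster has diameter less than $3\delta$ and stays at distance at least $\delta$ from all other particles.

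For $i\in I$, define the external drift
$$H_i=\theta\sum_{j\notin I}\frac1{X_i-X_j}-aX_i,$$
and set $H_i=0$ for $i\notin I$. Put $z=E_N+\mathrm i\theta^{1/2}$. On $\mathsf G$, for $i\in I$ and $j\notin I$,
$$\Big|\frac1{X_i-X_j}-\frac1{z-X_j}\Big|\le\frac C{|z-X_j|^2}.$$
Also $\sum_j|z-X_j|^{-2}=\theta^{-3/2}|\operatorname{Im}\mathsf M|$. Hence $|H|\le C(1+|\mathsf M|)$. So on $\mathsf G$ we have $\int_0^T|H|^2dt<K'$, with $K'$ independent of $N$.

Set $H$ to zero once $\int|H|^2dt$ reaches $K'$. By Girsanov's theorem, there is an equivalent measure $\mathbb Q$ under which $\tilde B=B+\int H\,dt$ is a Brownian motion, and $\mathbb E_{\mathbb Q}(d\mathbb P/d\mathbb Q)^2\le e^{K'}$.

On each interval, start a free particle, or the pair of Lemma 6.1, from the current position of the cluster, and drive it by the components of $\tilde B$ indexed by $I$. On $\mathsf G$ this solution coincides with the cluster. Indeed, $1/r$ is decreasing, so the gap equation has at most one solution for each driving path.

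Let $f_\ell$ be the increment process of the particle labelled $k$ in the solution on the $\ell$th interval. Let $\mathsf E_\ell$ be the event that the gap of this solution, if there is one, starts at or above $\delta'$ and stays below $3\delta$. By Lemma 6.1,
$$\mathbb E_{\mathbb Q}\big[\Phi(f_\ell)\mathbf 1_{\mathsf E_\ell}\mid\text{the past}\big]\le C\|\Phi\|_{L^2(W_{T/m})}.$$
Apply this for $\ell=m,m-1,\dots,1$ in turn. We obtain
$$\mathbb Q\big(X_k-X_k(0)\in A,\ \mathsf G\big)\le C^m\,W(A)^{1/2}.$$
The Cauchy–Schwarz inequality then gives, for large $N$,
$$\mathbb P\big(X_k-X_k(0)\in A\big)\le\varepsilon+C_\varepsilon W(A)^{1/4}.$$

For open $A$, this bound passes to $\mathcal L_k$ by (F2). A $W$-null set lies in open sets of arbitrarily small $W$-measure, so its probability for $\mathcal L_k-\mathcal L_k(0)$ is at most $\varepsilon$. Since $\varepsilon$ was arbitrary, the theorem follows. ∎
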